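\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\dvg}{\,\mathrm{d}v_g}
\newcommand{\gcan}{g_{\mathrm{can}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\lbar}{\overline{\lambda}}
\DeclareMathOperator{\tr}{tr}

\allowdisplaybreaks

\title[Maximal metrics of low multiplicity]{Maximal metrics of low multiplicity for Laplace eigenvalues on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A metric that maximizes a normalized Laplace eigenvalue on a closed surface is induced by a branched minimal immersion into a sphere, so the eigenvalue has multiplicity at least three. We determine the optimal form of this bound for the first eigenvalue. (1) Except on the sphere and on the orientable surface of genus two, every local maximum of the first normalized eigenvalue has multiplicity at least five, and five is attained. (2) For any eigenvalue, a local maximum of multiplicity at most four is induced by an unobstructed holomorphic map to $\Sph^2$. (3) A minimal surface in $\Sph^3$ whose coordinates span an eigenspace is never a local maximum, even among metrics invariant under a finite group of its symmetries contained in $SO(4)$.
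\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Takahashi \cite{Tak}, an isometric immersion of a surface into the unit sphere is minimal exactly when its coordinates are eigenfunctions of the Laplacian with eigenvalue $2$. Such immersions arise when one optimizes eigenvalues. Let $\Sigma$ be a closed connected surface, and let
\[
0=\lambda_0(g)<\lambda_1(g)\le\lambda_2(g)\le\cdots
\]
be the Laplace eigenvalues of a metric $g$ on $\Sigma$. Set
\[
\lbar_k(g)=\lambda_k(g)\,|\Sigma|_g,\qquad \Lambda_1(\Sigma)=\sup_g\lbar_1(g),
\]
where $|\Sigma|_g$ is the area and the supremum is over smooth metrics. Nadirashvili \cite{Nad} and El Soufi and Ilias \cite{EI00,EI08} showed that a metric which is extremal for $\lbar_k$ is, up to scale, induced by a minimal immersion into some sphere, whose coordinates are $\lambda_k$-eigenfunctions. By work of Petrides \cite{Pet14,Pet24} and of Karpukhin, Petrides and Stern \cite{KPS}, the value $\Lambda_1(\Sigma)$ is attained on every closed surface, provided that conical singularities and branched immersions are allowed.

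The dimension of the target sphere is governed by the multiplicity of the eigenvalue. Maximal metrics for $\lbar_1$ are known on five surfaces.
\begin{itemize}
\item On the sphere, the round metric is maximal (Hersch \cite{Her}). The multiplicity is $3$.
\item On the projective plane, the metric of the Veronese surface in $\Sph^4$ is maximal (Li and Yau \cite{LY}). The multiplicity is $5$.
\item On the torus, the flat equilateral metric is maximal (Nadirashvili \cite{Nad}). The multiplicity is $6$.
\item On the Klein bottle, the metric of a bipolar Lawson surface in $\Sph^4$ is maximal \cite{JNP,EGJ,CKM}. The multiplicity is $5$.
\item In genus two, certain branched double covers of the round sphere are maximal (Nayatani and Shoda \cite{NS}, confirming a conjecture of \cite{JLNNP}). Among them there are metrics of multiplicity $3$.
\end{itemize}
Multiplicity four, which corresponds to minimal surfaces in $\Sph^3$, is missing from this list. On the other hand, $\Sph^3$ contains many minimal surfaces immersed by first eigenfunctions. Karpukhin, Kusner, McGrath and Stern \cite{KKMS} produced large families of them by maximizing $\lbar_1$ among metrics invariant under a group that contains a reflection. This raises the question of which surfaces carry a maximal metric of multiplicity three or four. The only lower bound we know of that applies to every surface is three. Related evidence comes from Karpukhin \cite{Kar13}, who showed that the known extremal metrics on the torus and the Klein bottle, with few exceptions, are not global maxima. For the Steklov problem in genus one, Chen and Osting \cite{CO} found numerically that several free boundary minimal surfaces in the three-ball are saddle points.

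In this work we answer the question, for local as well as for global maxima.

We first fix the terminology. A \emph{metric} is a tensor $g=\rho h$, where $h$ is a smooth Riemannian metric and $\rho\ge0$ is a smooth function with finitely many zeros. This includes all metrics induced by branched minimal immersions, and in particular the maximal metrics mentioned above. We write $\Sigma'=\{\rho>0\}$. Eigenvalues are defined by the usual min-max formula on $H^1(\Sigma)$. We call $g$ a \textbf{local maximum} of $\lbar_k$ if
\[
\lbar_k(g_t)\le\lbar_k(g)\quad\text{for all small } t
\]
whenever $g_t$ is a smooth path of metrics with $g_0=g$ that agrees with $g$ outside a compact subset of $\Sigma'$. Every global maximum is a local maximum in this sense.

\begin{thmA}
Let $g$ be a local maximum of $\lbar_1$ on a closed surface $\Sigma$, and suppose that $\lambda_1(g)$ has multiplicity at most four. Then, up to scale, one of the following holds:
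\begin{enumerate}
\item $(\Sigma,g)$ is the round sphere;
\item $\Sigma$ is orientable of genus two, and $g$ is the pullback of the round metric by a holomorphic map of degree two.
\end{enumerate}
In particular, on every other closed surface the first eigenvalue of a maximal metric has multiplicity at least five.
\end{thmA}

The list above shows that both exceptions occur, and that five cannot be replaced by six. Theorem A is deduced from a statement about all eigenvalues.

\begin{thmB}
Let $k\ge1$ and let $g$ be a local maximum of $\lbar_k$ on a closed surface $\Sigma$. Suppose that $\lambda_k(g)=2$ has multiplicity at most four. Then $\Sigma$ is orientable, and $g=x^*\gcan$ for a holomorphic map $x:\Sigma\to\Sph^2$ such that
\[
H^1(\Sigma,x^*T\Sph^2)=0 .
\]
The degree $d$ of $x$ and the genus $\gamma$ of $\Sigma$ satisfy $2d\ge\gamma+2$.
\end{thmB}

Thus on a non-orientable surface every local maximum of every $\lbar_k$ has multiplicity at least five. The main case to be excluded in Theorem B is that of minimal surfaces in $\Sph^3$. For these we prove a more precise result.

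\begin{thmC}
Let $x:\Sigma\to\Sph^3$ be a branched minimal immersion whose image is not contained in a great sphere, and let $g=x^*\gcan$. Suppose that the eigenspace of $g$ with eigenvalue $2$ is spanned by the coordinates of $x$. Then there is a smooth path of metrics $g_t$ of constant area, with $g_0=g$ and $g_t=g$ near the branch points, such that
\[
\lambda_k(g_t)>2\quad\text{for all small } t>0\text{ and all } k \text{ with }\lambda_k(g)=2 .
\]
If $\Gamma$ is a finite group of diffeomorphisms of $\Sigma$ such that $x\circ\tau=R_\tau x$ with $R_\tau\in SO(4)$ for each $\tau\in\Gamma$, then the metrics $g_t$ can be chosen $\Gamma$-invariant.
\end{thmC}

The last assertion limits the equivariant method. Maximization under a finite group can produce a minimal surface in $\Sph^3$ with a four-dimensional eigenspace only if some element of the group reverses the orientation of $\Sph^3$, as the reflections in \cite{KKMS} do.

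The proofs rest on a second order computation in which the conformal structure is varied. Such variations were compared with the second variation of energy by Ejiri and Micallef \cite{EM} and by Fraser and Schoen \cite{FS}. For a surface in $\Sph^3$ we vary the conformal structure in the direction $JA$, where $A$ is the shape operator and $J$ is the rotation by a right angle. This is the tensor that generates Lawson's associated family \cite{Law}. Along it, the coordinate functions remain eigenfunctions to first order, while their energy grows to second order. For a branched cover of $\Sph^2$ we use instead a direction in which the map cannot stay holomorphic.

Two points are left open. If the eigenspace has dimension five or more, we do not exclude that a proper subspace of it defines a minimal immersion into $\Sph^3$ (see Remark \ref{rmk:five}). We also do not know whether multiplicity five occurs for a maximal metric on an orientable surface of genus at least three.

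In Section \ref{sec:second} we establish a criterion for raising a multiple eigenvalue. It is applied in Section \ref{sec:S3} to prove \textbf{Theorem C}. Section \ref{sec:S2} treats holomorphic maps and contains the proofs of \textbf{Theorem B} and \textbf{Theorem A}.

\section{Second variation of a multiple eigenvalue}\label{sec:second}

Fix a metric $g=\rho h$ for which $2$ is an eigenvalue, and let $\cE$ be the corresponding eigenspace. Gradients and pointwise norms are taken with respect to $g$ on $\Sigma'$. The Dirichlet integral is conformally invariant, and by the Poincar\'e inequality $\int_\Sigma(|\nabla u|^2+u^2)\dvg$ defines a norm equivalent to that of $H^1(\Sigma)$. Hence the spectrum of $g$ is discrete. The elements of $\cE$ solve $\Delta_hu+2\rho u=0$, so they are smooth on $\Sigma$. By unique continuation \cite{Aro}, a nonzero element of $\cE$ cannot vanish on an open set.

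Consider the symmetric bilinear form
\[
q(u,w)=\int_\Sigma\big(\langle\nabla u,\nabla w\rangle-2uw\big)\dvg,\qquad u,w\in H^1(\Sigma).
\]
Its kernel is $\cE$. Let $\cF\subset H^1(\Sigma)$ be the $L^2(\mathrm{d}v_g)$-orthogonal complement of $\cE$, and let $j$ be the number of eigenvalues smaller than $2$, counted with multiplicity. Then $\cF$ is the $q$-orthogonal sum of a $j$-dimensional space on which $q$ is negative definite and a space on which $q$ is coercive. In particular $q$ identifies $\cF$ with its dual.

\subsection{Deformations}
Let $\cP$ be the vector space of pairs $p=(B,f)$, where
\begin{itemize}
\item $B$ is a smooth field of symmetric trace-free endomorphisms of $T\Sigma$;
\item $f$ is a smooth function with $\int_\Sigma f\dvg=0$;
\item both $B$ and $f$ have compact support in $\Sigma'$.
\end{itemize}
Given $p=(B,f)$ and $p'=(B',f')$ in $\cP$, define for small $t$
\begin{equation}\label{eq:path}
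g_t(X,Y)=(1+tf+t^2f')\;g\big(e^{-tB-t^2B'}X,Y\big).
\end{equation}
Since $B$ and $B'$ are trace-free, $\mathrm{d}v_{g_t}=(1+tf+t^2f')\dvg$, and the area of $g_t$ is constant. The analogue of $q$ for the metric $g_t$ is
\[
q_t(u,w)=\int_\Sigma\Big(\big\langle e^{tB+t^2B'}\nabla u,\nabla w\big\rangle-2(1+tf+t^2f')uw\Big)\dvg .
\]
Write
\[
q_p(u,w)=\int_\Sigma\big(\langle B\nabla u,\nabla w\rangle-2fuw\big)\dvg .
\]
Then, in the norm of bounded bilinear forms on $H^1(\Sigma)$,
\begin{equation}\label{eq:expansion}
q_t(u,w)=q(u,w)+t\,q_p(u,w)+t^2\Big(q_{p'}(u,w)+\frac12\int_\Sigma\langle B\nabla u,B\nabla w\rangle\dvg\Big)+O(t^3).
\end{equation}

For $u\in\cE$, let $G_pu\in\cF$ be the unique solution of
\begin{equation}\label{eq:G}
q(G_pu,w)+q_p(u,w)=0\qquad\text{for all }w\in\cF .
\end{equation}
We define two quadratic forms on $\cE$:
\[
M_p(u)=q_p(u,u),\qquad N_p(u)=\frac12\int_\Sigma|B\nabla u|^2\dvg-q(G_pu,G_pu).
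\]
Observe that $M_p$ is linear in $p$, while $N_p$ is quadratic in $p$.

\begin{lemma}\label{lem:raise}
Suppose that $M_p$ is positive semidefinite and $N_p+M_{p'}$ is positive definite. Then the path \eqref{eq:path} satisfies $\lambda_k(g_t)>2$ for all small $t>0$ and all $k$ with $\lambda_k(g)=2$.
\end{lemma}

\begin{proof}
For small $t$, the restriction of $q_t$ to $\cF$ is still nondegenerate of index $j$. So for each $u\in\cE$ there is a unique $w_t(u)\in\cF$ such that $u+w_t(u)$ is $q_t$-orthogonal to $\cF$. By \eqref{eq:expansion} and \eqref{eq:G},
\[
w_t(u)=t\,G_pu+O(t^2).
\]
Using $q(u,\cdot)=0$ and $q_p(u,G_pu)=-q(G_pu,G_pu)$, we obtain
\begin{align*}
q_t\big(u+w_t(u),u+w_t(u)\big)&=q_t(u,u)+q_t(u,w_t(u))\\
&=t\,M_p(u)+t^2\big(N_p(u)+M_{p'}(u)\big)+O(t^3).
\end{align*}
For small $t>0$ this quadratic form on $\cE$ is positive definite. Thus $H^1(\Sigma)$ is the $q_t$-orthogonal sum of $\cF$ and a space on which $q_t$ is positive definite, and $q_t$ is nondegenerate of index $j$. This means that exactly $j$ eigenvalues of $g_t$ are at most $2$, that is, $\lambda_j(g_t)>2$. Every $k$ with $\lambda_k(g)=2$ satisfies $k\ge j$.
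\end{proof}

\subsection{Isometric eigenmaps}
An \emph{isometric eigenmap of rank $r$} is a map
\[
x=(x_1,\dots,x_r):\Sigma\to\Sph^{r-1}\subset\R^r
\]
whose components are linearly independent elements of $\cE$ and which satisfies $x^*\gcan=g$. Such a map is a branched minimal immersion, and $r\ge3$. For a quadratic form $N$ on $\cE$ we put
\[
\tr_xN=\sum_{a=1}^rN(x_a).
\]

The next lemma is the separation argument of \cite{Nad,EI00}, applied to an affine subspace instead of a linear one.

\begin{lemma}\label{lem:sep}
Let $N$ be a quadratic form on $\cE$ with $\tr_xN>0$ for every isometric eigenmap $x$. Then $N+M_{p'}$ is positive definite for some $p'\in\cP$. In particular, if $g$ is a local maximum of $\lbar_k$ and $\lambda_k(g)=2$, then an isometric eigenmap exists.
\end{lemma}

\begin{proof}
Suppose that the affine space $\{N+M_{p'}:p'\in\cP\}$ misses the open convex cone of positive definite forms. Then there is a nonzero linear functional $\ell$ that is nonnegative on the cone and nonpositive on the affine space. Consequently $\ell(N)\le0$, and $\ell(M_{p'})=0$ for every $p'$. Since $\ell$ is nonnegative on the cone, it has the form $\ell(T)=\sum_aT(x_a)$ for some linearly independent $x_1,\dots,x_r\in\cE$. With $x=(x_1,\dots,x_r)$ we get
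\[
\int_\Sigma\Big(\sum_a\langle B'\nabla x_a,\nabla x_a\rangle-2f'|x|^2\Big)\dvg=0\qquad\text{for all }(B',f')\in\cP .
\]
Varying $f'$ shows that $|x|$ is constant, and we rescale $\ell$ so that $|x|=1$. Varying $B'$ shows that $\sum_adx_a\otimes dx_a$ is a pointwise multiple of $g$. The identity $\Delta_g|x|^2=0$ gives $|dx|^2=2$, so this multiple is $1$. Thus $x$ is an isometric eigenmap with $\tr_xN\le0$, a contradiction.

If there is no isometric eigenmap, the hypothesis holds for $N=0$. Lemma \ref{lem:raise} with $p=0$ then shows that $g$ is not a local maximum.
\end{proof}

In low codimension there is only one trace to check. The computation for $r=4$ below also appears in the proof of \cite[Theorem 3.1]{KST}.

\begin{lemma}\label{lem:unique}
Let $x$ be an isometric eigenmap of the largest possible rank $r$, and suppose that $r\le4$. Then $\tr_y=\tr_x$ for every isometric eigenmap $y$.
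\end{lemma}

\begin{proof}
The map $(x,y)/\sqrt2$ takes values in a unit sphere and induces $g$. After an orthogonal change of coordinates and the removal of vanishing components, it is an isometric eigenmap whose rank is the dimension of the span of all the $x_a$ and $y_b$. By maximality, $y=Cx$ for some matrix $C$. The symmetric $r\times r$ matrix $S=C^TC-I$ satisfies
\begin{equation}\label{eq:S}
\langle Sx,x\rangle=0,\qquad\langle S\,dx(X),dx(Y)\rangle=0\quad\text{for all }X,Y .
\end{equation}
It suffices to show that $S=0$.

If $r=3$, the image of $x$ has interior points in $\Sph^2$, and the first equation in \eqref{eq:S} gives $S=0$.

Let $r=4$. On a small disc in $\Sigma'$ choose a unit normal $\nu$, and let $A$ be the shape operator, so that $d\nu=-dx\circ A$. The tensor $A$ does not vanish identically on the disc. Otherwise $\nu$ would be constant, and the nonzero eigenfunction $\langle x,\nu\rangle$ would vanish on the disc. Differentiating the first equation in \eqref{eq:S} gives $\langle Sx,dx\rangle=0$, so $Sx=\varphi\nu$ for some function $\varphi$. Differentiating again and using the second equation, we find $\varphi A=0$. Hence $Sx$ vanishes on an open set. Its components belong to $\cE$, so $Sx\equiv0$. As the $x_a$ are linearly independent, $S=0$.
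\end{proof}

\subsection{A criterion for non-maximality}
The natural deformations in the next two sections are singular at the branch points. We therefore work with the space $\overline{\cP}$ of pairs $(B,f)$ of class $L^2(\mathrm{d}v_g)$, with $B$ symmetric and trace-free and $\int_\Sigma f\dvg=0$. The space $\cP$ is dense in $\overline{\cP}$.

If $x$ is an isometric eigenmap, then $|x_a|\le1$ and $|\nabla x_a|\le1$. So $q_p(x_a,w)$ is defined for every $p\in\overline{\cP}$, and
\begin{equation}\label{eq:bound}
|q_p(x_a,w)|\le C\,\|p\|_{L^2}\,\|w\|_{H^1}.
\end{equation}
For $\R^r$-valued maps we write $q(V,W)=\sum_aq(V_a,W_a)$, and similarly for $q_p$.

\begin{prop}\label{prop:criterion}
Let $x$ be an isometric eigenmap of the largest possible rank $r$. Assume that $r\le4$ and $\dim\cE\le r+1$. Suppose that there are $p_0=(B_0,f_0)\in\overline{\cP}$ and $V\in H^1(\Sigma,\R^r)$ such that
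\begin{equation}\label{eq:lin}
q(V,W)+q_{p_0}(x,W)=0\qquad\text{for all }W\in H^1(\Sigma,\R^r),
\end{equation}
and
\begin{equation}\label{eq:gain}
\frac12\int_\Sigma|B_0|^2\dvg>q(V,V).
\end{equation}
Then there is a path of the form \eqref{eq:path} such that $\lambda_k(g_t)>2$ for all small $t>0$ and all $k$ with $\lambda_k(g)=2$.

If a finite group $\Gamma$ of isometries of $g$ preserves $p_0$ and the span of the $x_a$, then the metrics $g_t$ can be chosen $\Gamma$-invariant.
\end{prop}

\begin{proof}
For $p=(B,f)\in\overline{\cP}$ define
\[
R(p)=\big(q_p(x_a,\cdot)|_{\cE}\big)_{a=1}^r,\qquad
\Theta(p)=\frac12\int_\Sigma|B|^2\dvg-\sum_aq(G_px_a,G_px_a).
\]
By \eqref{eq:bound}, $R$ is a continuous linear map into a finite-dimensional space and $\Theta$ is a continuous quadratic form. Since $x$ is isometric, $\sum_a|B\nabla x_a|^2=|B|^2$. Therefore
\[
\Theta(p)=\tr_xN_p\qquad\text{for }p\in\cP .
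\]

Taking the components of $W$ in $\cE$ in \eqref{eq:lin} gives $R(p_0)=0$. Taking them in $\cF$ shows that $G_{p_0}x_a$ is the projection of $V_a$ to $\cF$ along $\cE$. So \eqref{eq:gain} says that $\Theta(p_0)>0$.

We now replace $p_0$ by a smooth pair. The subspace $R(\cP)$ is dense in the finite-dimensional space $R(\overline{\cP})$, so the two coincide. Fix a linear right inverse $\sigma:R(\cP)\to\cP$ of $R$. If $p_n\in\cP$ converges to $p_0$, then $p_n-\sigma R(p_n)$ lies in $\cP\cap\ker R$ and also converges to $p_0$. Hence there is $p\in\cP$ with
\begin{equation}\label{eq:p}
R(p)=0\qquad\text{and}\qquad\Theta(p)>0 .
\end{equation}

The first condition says that each $x_a$ lies in the kernel of $M_p$. This kernel thus has codimension at most one in $\cE$, so $M_p$ is semidefinite. The conditions \eqref{eq:p} are unchanged if we replace $p$ by $-p$, and we may assume that $M_p$ is positive semidefinite.

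By Lemma \ref{lem:unique}, $\tr_yN_p=\Theta(p)>0$ for every isometric eigenmap $y$. Lemma \ref{lem:sep} gives $p'\in\cP$ such that $N_p+M_{p'}$ is positive definite, and Lemma \ref{lem:raise} gives the required path.

For the last assertion, note that averaging over $\Gamma$ is continuous on $\overline{\cP}$, preserves $\cP$ and $\ker R$, and fixes $p_0$. So we may take $p$ in \eqref{eq:p} to be invariant. Then $N_p$ is invariant. If $\overline{p}{}'$ is the average of $p'$, then $N_p+M_{\overline{p}{}'}$ is an average of positive definite forms, so it is positive definite. The path defined by $p$ and $\overline{p}{}'$ is invariant.
\end{proof}

\section{Minimal surfaces in the three-sphere}\label{sec:S3}

Let $x:\Sigma\to\Sph^3$ be a branched minimal immersion and let $g=x^*\gcan$. Fix an orientation of $\R^4$. A local orientation of $\Sigma'$ determines the rotation $J$ by a right angle and a unit normal $\nu$, for which $(x,dx(X),dx(JX),\nu)$ is a positive basis whenever $X\ne0$. As before, let $d\nu=-dx\circ A$. Define
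\begin{equation}\label{eq:JA}
B_0=JA .
\end{equation}
Reversing the local orientation changes the signs of both $J$ and $A$. Hence $B_0$ is globally defined on $\Sigma'$, whether or not $\Sigma$ is orientable. By minimality $A$ is symmetric and trace-free, so it anticommutes with $J$. It follows that $B_0$ is symmetric and trace-free, and $|B_0|=|A|$.

\begin{lemma}\label{lem:JA}
The tensor $B_0$ is of class $L^2(\mathrm{d}v_g)$, and for $a=1,\dots,4$
\[
\int_\Sigma\langle B_0\nabla x_a,\nabla w\rangle\dvg=0\qquad\text{for all }w\in H^1(\Sigma).
\]
\end{lemma}

\begin{proof}
Passing to the orientable double cover if necessary, we may assume that $\Sigma$ is oriented. We recall why $\nu$ extends smoothly over the branch points. The map $x$ is harmonic. So, in a conformal coordinate $z$, the derivative $\partial_zx$ is a holomorphic section of $x^*T\Sph^3\otimes\mathbb{C}$ for the holomorphic structure of Koszul and Malgrange \cite{KM}. Near a branch point we can therefore write $\partial_zx=z^m\xi$, where $\xi$ is smooth and nowhere zero. By conformality, $\operatorname{Re}\xi$ and $\operatorname{Im}\xi$ are orthogonal and have equal length. They span the tangent plane, which thus extends smoothly together with its orientation.

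By the conformal invariance of the Dirichlet integral,
\[
\int_\Sigma|B_0|^2\dvg=\int_\Sigma|d\nu|^2\dvg<\infty .
\]
The equation $d\nu=-dx\circ A$ means that $\nabla\nu_a=-A\nabla x_a$, so $B_0\nabla x_a=-J\nabla\nu_a$. For smooth $w$, Stokes' theorem gives
\[
\int_\Sigma\langle B_0\nabla x_a,\nabla w\rangle\dvg=-\int_\Sigma d\nu_a\wedge dw=0 .
\]
The general case follows by density.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem C}]
The image of $x$ is not contained in a great sphere, so the four coordinates are linearly independent. Thus $x$ is an isometric eigenmap of rank $4=\dim\cE$.

We apply Proposition \ref{prop:criterion} with
\[
p_0=(JA,0)\qquad\text{and}\qquad V=0 .
\]
Equation \eqref{eq:lin} holds by Lemma \ref{lem:JA}. Inequality \eqref{eq:gain} reads $\int_\Sigma|A|^2\dvg>0$. This is true because $A\not\equiv0$, as we saw in the proof of Lemma \ref{lem:unique}. The first assertion follows.

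Now let $x\circ\tau=R_\tau x$ with $R_\tau\in O(4)$. Then $\tau$ is an isometry of $g$ that preserves the span of the $x_a$. Choose local orientations near a point and near its image so that $\tau$ preserves them. Then $\tau^*J=J$ and $\nu\circ\tau=(\det R_\tau)R_\tau\nu$, and therefore
\[
\tau^*(JA)=(\det R_\tau)\,JA .
\]
If every $R_\tau$ lies in $SO(4)$, then $p_0$ is $\Gamma$-invariant. The second assertion now follows from the last part of Proposition \ref{prop:criterion}.
\end{proof}

\begin{rmk}
For the Clifford torus the deformation can be followed explicitly. Here $g=\frac12(du^2+dv^2)$ on $(\R/2\pi\mathbb{Z})^2$, and $B_0$ has eigenvalues $\pm1$ along the diagonals. For the flat metric $g(e^{-tB_0}\cdot,\cdot)$, the four coordinate functions have eigenvalue $2\cosh t$, while two other eigenfunctions have eigenvalue $4e^{-t}$. These values meet when $e^{2t}=3$. At that time $\lbar_1=8\pi^2/\sqrt3$, and the metric is the maximal equilateral one.
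\end{rmk}

\begin{rmk}\label{rmk:five}
Proposition \ref{prop:criterion} allows one extra eigenfunction. The same proof therefore applies when $\dim\cE=5$, provided that there is no isometric eigenmap of rank five. Consequently, if a local maximum of multiplicity five admits an isometric eigenmap of rank four, then it also admits one of rank five.
\end{rmk}

\section{Branched covers of the two-sphere}\label{sec:S2}

Let $x:\Sigma\to\Sph^2$ be an isometric eigenmap of rank three. It is a local isometry on $\Sigma'$, so it orients $\Sigma'$, and hence $\Sigma$. For this orientation and the conformal structure of $g$, the map $x$ is holomorphic. If $d$ is its degree, then $|\Sigma|_g=4\pi d$.

\subsection{Obstructed maps}
The pullback $L=x^*T\Sph^2$ is a holomorphic line bundle of degree $2d$. We regard its sections as maps $V:\Sigma\to\R^3$ with $\langle V,x\rangle=0$. The pulled back Levi-Civita connection is given by
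\begin{equation}\label{eq:conn}
dV=\nabla V-\langle V,dx\rangle\,x .
\end{equation}
Let $DV$ be the complex antilinear part of $\nabla V:T\Sigma\to L$. Then $D$ is the Cauchy--Riemann operator of $L$. By Hodge theory, the space of smooth antilinear maps $T\Sigma\to L$ is the $L^2$-orthogonal sum of the image of $D$ and a space $\mathcal{H}\cong H^1(\Sigma,L)$. The $L^2$ product used here is conformally invariant, so the zeros of $\rho$ play no role in this decomposition.

The following identity is the classical formula for the second variation of energy at a holomorphic map. We include the short proof.

\begin{lemma}\label{lem:weitz}
For smooth sections $V,W$ of $L$ we have
\[
q(V,W)=2\int_\Sigma\langle DV,DW\rangle\dvg .
\]
\end{lemma}

\begin{proof}
It suffices to take $W=V$. Since $x$ is isometric, \eqref{eq:conn} gives $|dV|^2=|\nabla V|^2+|V|^2$. Any linear map $T$ between oriented Euclidean planes, with antilinear part $T^-$, satisfies $|T|^2=2|T^-|^2+2\det T$. Hence
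\[
|dV|^2-2|V|^2=2|DV|^2+\big(2\det\nabla V-|V|^2\big).
\]
The smooth one-form $\alpha=\langle x\times V,dV\rangle$ satisfies $d\alpha=(2\det\nabla V-|V|^2)\dvg$. So the last bracket integrates to zero.
\end{proof}

\begin{prop}\label{prop:obstructed}
If $H^1(\Sigma,L)\ne0$, then there are $p_0\in\overline{\cP}$ and $V$ satisfying \eqref{eq:lin} and \eqref{eq:gain}.
\end{prop}

\begin{proof}
Let $\eta_0\in\mathcal{H}$ be nonzero. Choose a smooth function $\chi\ge0$ with compact support in $\Sigma'$ such that $\chi\eta_0\not\equiv0$, and define $B_0$ by
\[
dx\circ B_0=\chi\eta_0 .
\]
The endomorphism $B_0$ is antilinear, which means that it is symmetric and trace-free. By the Hodge decomposition there is a smooth section $V$ of $L$ such that
\begin{equation}\label{eq:eta}
\eta:=DV+\tfrac12\,dx\circ B_0\in\mathcal{H}.
\end{equation}
We have $\eta\ne0$, because
\[
\int_\Sigma\langle\eta,\eta_0\rangle\dvg=\frac12\int_\Sigma\chi|\eta_0|^2\dvg>0 .
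\]

Set $f_0=\langle dV,dx\rangle$. Since $|f_0|\le\sqrt2\,|dV|$, this function belongs to $L^2(\mathrm{d}v_g)$. For a smooth function $w$, the equation $q(x,wV)=0$ and the condition $\langle V,x\rangle=0$ give
\begin{equation}\label{eq:f0}
\int_\Sigma\big(\langle V,dx(\nabla w)\rangle+wf_0\big)\dvg=0 .
\end{equation}
The choice $w=1$ shows that $f_0$ has mean zero. Thus $p_0=(B_0,f_0)$ belongs to $\overline{\cP}$.

We check \eqref{eq:lin}. By density and linearity it is enough to consider smooth $W$ that are either sections of $L$ or multiples of $x$.

If $W$ is a section of $L$, then $\langle x,W\rangle=0$, and $dx\circ B_0$ is antilinear with values in $L$. So
\[
q_{p_0}(x,W)=\int_\Sigma\langle dx\circ B_0,dW\rangle\dvg=\int_\Sigma\langle dx\circ B_0,DW\rangle\dvg .
\]
By Lemma \ref{lem:weitz} and \eqref{eq:eta},
\[
q(V,W)+q_{p_0}(x,W)=2\int_\Sigma\langle\eta,DW\rangle\dvg=0 .
\]

If $W=wx$, then $dW=dw\otimes x+w\,dx$. By \eqref{eq:conn} and \eqref{eq:f0},
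\[
q(V,wx)=\int_\Sigma\big(-\langle V,dx(\nabla w)\rangle+wf_0\big)\dvg=2\int_\Sigma wf_0\dvg .
\]
On the other hand, since $\tr B_0=0$,
\[
q_{p_0}(x,wx)=\int_\Sigma\big(w\tr B_0-2wf_0\big)\dvg=-2\int_\Sigma wf_0\dvg .
\]
The two terms cancel, and \eqref{eq:lin} is proved.

Finally, the decomposition $\frac12\,dx\circ B_0=\eta-DV$ is $L^2$-orthogonal, and $|dx\circ B_0|=|B_0|$. Using Lemma \ref{lem:weitz} once more, we get
\[
\frac12\int_\Sigma|B_0|^2\dvg-q(V,V)=2\int_\Sigma|\eta|^2\dvg>0,
\]
which is \eqref{eq:gain}.
\end{proof}

\begin{proof}[Proof of \textbf{Theorem B}]
By Lemma \ref{lem:sep} there is an isometric eigenmap. Choose one, $x$, of the largest possible rank $r$. Then $3\le r\le\dim\cE\le4$.

If $r=4$, the coordinates of $x$ span $\cE$, and Theorem C contradicts the local maximality of $g$. Hence $r=3$, the surface $\Sigma$ is orientable, and $x$ is holomorphic. Since $\dim\cE\le r+1$, Propositions \ref{prop:criterion} and \ref{prop:obstructed} show that $H^1(\Sigma,L)=0$.

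The Riemann--Roch theorem now gives
\[
\dim_{\mathbb{C}}H^0(\Sigma,L)=2d+1-\gamma .
\]
The holomorphic vector fields of $\Sph^2$ pull back to a three-dimensional space of holomorphic sections of $L$. Therefore $2d+1-\gamma\ge3$.
\end{proof}

\subsection{The first eigenvalue}
We use the following known results for the closed orientable surface $\Sigma_\gamma$ of genus $\gamma$. The inequality of Yang and Yau \cite{YY}, in the form given by El Soufi and Ilias \cite{EI84}, states that
\begin{equation}\label{eq:YY}
\Lambda_1(\Sigma_\gamma)\le8\pi\left\lfloor\frac{\gamma+3}{2}\right\rfloor .
\end{equation}
It is strict for $\gamma=1$, since $\Lambda_1(\Sigma_1)=8\pi^2/\sqrt3$ by \cite{Nad}. It is strict for every $\gamma\ge3$ by a theorem of Karpukhin \cite{Kar19}.

These bounds also hold for metrics $g=\rho h$ in our sense. Indeed, the smooth metrics $(\rho+\varepsilon)h$ have the same Dirichlet integral as $g$, and their densities converge uniformly to that of $g$. So their eigenvalues and areas converge to those of $g$ as $\varepsilon\to0$, and $\lbar_1(g)\le\Lambda_1(\Sigma)$.

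\begin{proof}[Proof of \textbf{Theorem A}]
Rescale $g$ so that $\lambda_1(g)=2$. By Theorem B, $\Sigma=\Sigma_\gamma$ is orientable and $g=x^*\gcan$ for a holomorphic map $x$ of degree
\[
d\ge\left\lceil\frac{\gamma+2}{2}\right\rceil=\left\lfloor\frac{\gamma+3}{2}\right\rfloor .
\]
Combining this with \eqref{eq:YY}, we find
\[
8\pi\left\lfloor\frac{\gamma+3}{2}\right\rfloor\le8\pi d=\lbar_1(g)\le\Lambda_1(\Sigma_\gamma)\le8\pi\left\lfloor\frac{\gamma+3}{2}\right\rfloor .
\]
So equality holds throughout, and in particular in \eqref{eq:YY}. This forces $\gamma\in\{0,2\}$. If $\gamma=0$, then $d=1$ and $x$ is an isometry onto the round sphere. If $\gamma=2$, then $d=2$.
\end{proof}

\end{document}
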